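# Sharp wavenumber-explicit $L^q$ bounds on the eigenfunctions and the resolvent of the Stokes operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove sharp $L^2\to L^q$ bounds, for all $2\le q\le\infty$, on the spectral clusters of the no-slip Stokes operator on bounded Lipschitz domains in $\mathbb R^d$, $d=2,3$. In particular, a normalised Stokes eigenfunction with eigenvalue $k^2$ is $O(k^{(d-1)/2})$ up to the boundary. We also find the sharp exponents for smooth domains.

For $q\ge 2(d+2)/(d-1)$, we then obtain $L^q$ resolvent estimates with the optimal dependence on the angle to the positive axis, and the exact range of $L^q$ Riesz summability of Stokes eigenfunction expansions. For example, the Riesz means of order $\alpha>0$ converge uniformly for every continuous solenoidal field vanishing on the boundary if and only if $\alpha>(d-1)/2$.

**Keywords:** Stokes operator, high frequency, spectral clusters, Bochner–Riesz means, Lipschitz domain.

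**AMS Subject Classifications:** 35P10, 35P20, 35Q30, 42B15, 76D07.

## 1 Introduction

### 1.1 Statement of the main results

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded, connected Lipschitz domain with outward unit normal $n$.

**Definition 1.1 (Solenoidal spaces).** Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(\Omega;\mathbb C^d)$. Its closure in $H^1$ is denoted by $V$, and its closure in $L^q$ by $X^q$, $2\le q\le\infty$.

The space $X^\infty$ consists of the divergence-free fields in $C(\overline\Omega)$ that vanish on $\partial\Omega$ [AG, Lemma 6.3].

**Definition 1.2 (Stokes operator, spectral clusters, Riesz means).** The Stokes operator $A$ is the self-adjoint operator in $X^2$ given by the form $\int_\Omega|\nabla u|^2$ on $V$. We set
$$\Pi_k:=\mathbf 1_{[k,k+1)}(\sqrt A),\qquad S_k^\alpha:=(1-k^{-2}A)_+^\alpha .$$

Thus $Au=k^2u$ means that, for some pressure $p$,
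$$-\Delta u+\nabla p=k^2u,\qquad \operatorname{div}u=0,\qquad u|_{\partial\Omega}=0 .$$
Let
$$\delta(q):=d\Big(\frac12-\frac1q\Big)-\frac12,\qquad q_d:=\frac{2(d+2)}{d-1},$$
so that $q_2=8$ and $q_3=5$. Constants implied by $\lesssim$ may depend on $\Omega$ and on the exponents, but not on spectral parameters or on the functions being estimated.

**Theorem 1.3 (Bounds on $\|\Pi_k\|_{X^2\to L^q}$).** *Let $2\le q\le\infty$ and $k\ge1$.*

*(a) For every $\Omega$ as above,*
$$\|\Pi_k\|_{X^2\to L^q}\lesssim\begin{cases}k^{\frac{2(d-1)}3(\frac12-\frac1q)},&q\le q_d,\\ k^{\delta(q)},&q\ge q_d.\end{cases}$$

*(b) If $d=3$ and $\partial\Omega$ is $C^\infty$, then*
$$\|\Pi_k\|_{X^2\to L^q}\lesssim\begin{cases}k^{\frac76(\frac12-\frac1q)},&q\le 22/5,\\ k^{\delta(q)},&q\ge 22/5.\end{cases}$$

**Theorem 1.4 (Bounds on the resolvent).** *Let $q_d\le q\le\infty$, $z\in\mathbb C\setminus[0,\infty)$, and $\eta:=\operatorname{dist}(z,[0,\infty))$. Then*
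$$\|(A-z)^{-1}\|_{X^q\to L^q}\lesssim\frac1\eta\Big(\frac{|z|}\eta\Big)^{\delta(q)}.\tag{1.1}$$

**Corollary 1.5 (Riesz summability).** *Let $q_d\le q\le\infty$ and $\alpha>0$. Then $S_k^\alpha g\to g$ in $L^q$ as $k\to\infty$ for every $g\in X^q$ if and only if $\alpha>\delta(q)$.*

**Remark 1.6 (Sharpness).** We show in §3 that the exponent $\delta(q)$ in both theorems is optimal on every domain. The first exponent in Theorem 1.3(a) is attained by eigenfunctions of the disc ($d=2$) and of a convex double cone ($d=3$). The first exponent in (b) is attained in the ball. We do not determine the critical Riesz index for $q<q_d$.

**Remark 1.7 (Comparison to previous results).** Even for smooth domains, the best general bound on no-slip eigenfunctions that we know of in the literature is $k^{d(1/2-1/q)}$, which comes from elliptic regularity and Sobolev embedding. Theorem 1.3 gains a factor $k^{1/2}$ for $q\ge q_d$.

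When $\eta\ge\varepsilon|z|$ and $q=\infty$, (1.1) reduces to the sectorial estimate. This was proved for smooth domains by Abe, Giga and Hieber [AG, AGH], for planar Lipschitz domains by Geng and Shen [GS], and for three-dimensional Lipschitz domains by Shen [Sh]. Those theorems do not specify the dependence on $\varepsilon$. Theorem 1.4 shows that, on $X^\infty$, the optimal power is $\varepsilon^{-(d+1)/2}$.

**Remark 1.8 (The idea behind the theorems).** The energy–momentum tensor of a Stokes quasimode, extended by zero, has as its divergence a measure controlled by a Rellich identity. The pressure makes this tensor non-symmetric and indefinite. After averaging over a wavelength, however, the symmetric part of the pressure term can be absorbed by completing a square. The antisymmetric part then enters a bilinear Morawetz inequality with the favourable sign.

### 1.2 Motivation for proving Theorems 1.3 and 1.4

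There are two reasons for studying these bounds.

1. Stokes eigenfunctions are the standard Galerkin basis for viscous flow in a container. Theorem 1.3 measures how strongly they can concentrate.
2. Outside $L^2$, one needs a summation method to recover a field from its expansion in this basis. Exponentially damped truncations are studied in [FHR], and spectral multipliers under Hodge boundary conditions in [KU]. Under Hodge conditions the Stokes operator is the restriction of a local operator. This fails under the no-slip condition, and the usual arguments by Gaussian bounds or finite propagation speed do not apply. Theorem 1.4 replaces them.

### 1.3 Discussion of the results in the context of the scalar theory

For the Laplacian on closed manifolds, the sharp cluster bounds are due to Sogge [So1]. For smooth boundaries, the $L^\infty$ bound is due to Grieser [G] and Sogge [So2], and [So2] also treats Riesz means. Smith and Sogge [SS] proved the bound $k^{\delta(q)}$ for $q\ge8$ when $d=2$ and for $q\ge5$ when $d=3$. Gao, Zhang and Zhang [GZZ] recently reached the conjectured range in all dimensions. Their theorem is used here only for Theorem 1.3(b). The exponent $q_d$ also occurs for Lipschitz metrics [KoST], and bounds of the form (1.1) for the Laplacian on $\mathbb R^d$ are in [KL].

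Our proofs draw on the following earlier ideas.

1. Rellich identities for the Stokes system appear in [FKV], and are used for quasimodes on smooth domains in [CS].
2. Bounding the oscillation of the pressure by boundary averages of $\nabla u$, and absorbing it on a large ball, comes from [AGH, GS]. The case $q=\infty$ of Lemma 2.3 is essentially in [GS].
3. Lemma 2.5 uses a Morrey–Campanato estimate in the spirit of [PeV]. Its bilinear step is a stationary relative of the interaction Morawetz inequalities [CKSTT, PlV] and of Serre's inequalities for positive tensors [Se].
4. Theorem 1.3(b) uses a curved version of Ukai's half-space change of unknowns [U].

### 1.4 Outline of the paper

The upper bounds and the "if" part of Corollary 1.5 are proved in §2. The lower bounds and the "only if" part are proved in §3.

## 2 Proof of Theorems 1.3 and 1.4 and Corollary 1.5

We recall some elliptic estimates in §2.1 and bound the pressure and the boundary data in §2.2. An inequality for positive tensors is proved in §2.3 and applied to the Stokes system in §2.4. The main results follow in §§2.5–2.7.

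By [V, Theorem 1.12], $\Omega$ is the increasing union of smooth domains $\Omega_j$ of uniform Lipschitz character. **Until the last step of §2.5, $\Omega$ denotes one of these smooth domains, and all constants are uniform in $j$.** We fix a small $R_0\in(0,1]$, depending on the Lipschitz character, and write $\ell(x):=\operatorname{dist}(x,\partial\Omega)$. Repeated coordinate indices are summed, and $(\operatorname{div}T)_j:=\partial_lT_{jl}$.

### 2.1 Recap of elliptic estimates on Lipschitz domains

**Lemma 2.1 (Harmonic functions).** *If $v\in C^\infty(\overline\Omega)$ is harmonic, then*
$$\|\nabla v\|_{L^2(\partial\Omega)}\lesssim\|\partial_nv\|_{L^2(\partial\Omega)},\tag{2.1}$$
$$\sup_{t>0}\frac1t\int_{\{\ell<t\}}|v|^2+\int_\Omega\ell\,|\nabla v|^2\lesssim\|v\|^2_{L^2(\partial\Omega)}.\tag{2.2}$$
*There is also $\beta>0$ such that, if $x\in\overline\Omega$, $2r\le t\le\operatorname{diam}\Omega$, and $\partial_nv=0$ on $\partial\Omega\cap B(x,t)$, then*
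$$\operatorname{osc}_{\Omega\cap B(x,r)}v\lesssim(r/t)^\beta\,t^{-d/2}\|v\|_{L^2(\Omega\cap B(x,t))}.\tag{2.3}$$

*References for the proof.* The bound (2.1) is in [JK], and (2.2) follows from the nontangential-maximal-function and area-integral estimates of [D1, D2]. The bound (2.3) is the De Giorgi–Nash estimate, applied after flattening the boundary and reflecting evenly. ∎

**Lemma 2.2 (Local boundedness).** *Let $u,p\in C^\infty(\overline\Omega)$ satisfy $-\Delta u+\nabla p=G$, $\operatorname{div}u=0$ and $u|_{\partial\Omega}=0$. For $x\in\Omega$ and $r\le R_0$,*
$$|u(x)|^2\lesssim r^{-d}\int_{\Omega\cap B(x,r)}\big(|u|^2+r^2|\nabla u|^2+r^4|G|^2\big).$$

*Proof.* Rescale so that $r=1$. Choose $D$ with $\Omega\cap B(x,c)\subset D\subset\Omega\cap B(x,1)$, where $c\gtrsim1$ and $D$ is either a ball or the part of a coordinate cylinder above the graph of $\partial\Omega$.

Since $d\le3$, there is $s\in(d,6]$ such that the Dirichlet problem for the Stokes system in $D$, with force in $W^{-1,s}$ and divergence in $L^s$, has its velocity bounded in $W^{1,s}$. Both $s$ and the bound depend only on the Lipschitz constant. See [BS, MW], or [Sh, Lemma 2.2] after removing the divergence with Bogovskiĭ's operator.

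Normalise $p$ to have mean zero on $D$. Nečas's inequality gives $\|p\|_{L^2(D)}\lesssim\|\nabla u\|_{L^2(D)}+\|G\|_{L^2(D)}$. Take $\chi\in C_c^\infty(B(x,c))$ with $\chi(x)=1$. The pair $(\chi u,\chi p)$ has force
$$\chi G-2(\nabla\chi\cdot\nabla)u-u\Delta\chi+p\nabla\chi\in L^2\subset W^{-1,s}$$
and divergence $u\cdot\nabla\chi\in H^1\subset L^s$. The embedding $W^{1,s}\subset L^\infty$ completes the proof. ∎

### 2.2 Bounds on the pressure and the boundary data

In §§2.2 and 2.4, $u,p,f\in C^\infty(\overline\Omega)$ satisfy
$$-\Delta u+\nabla p-k^2u=f,\qquad\operatorname{div}u=\operatorname{div}f=0,\qquad u|_{\partial\Omega}=0,\quad f\cdot n|_{\partial\Omega}=0.\tag{2.4}$$
Since $k$ is real, we may assume in the proofs that $u,p,f$ are real. On $\partial\Omega$ we have $\partial_ju=n_j\partial_nu$, and hence $n\cdot\partial_nu=\operatorname{div}u=0$.

Let $k^{-1}\le R\le R_0$. Take a maximal $R$-separated set $\{x_i\}\subset\overline\Omega$ and let $B_i:=B(x_i,R)$. Let $\chi_i\in C_c^\infty(3B_i;[0,1])$ equal one on $2B_i$, with $|\nabla^j\chi_i|\lesssim R^{-j}$. With $c_i$ the mean of $p$ over $\Omega\cap3B_i$, define
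$$a_i:=R^{-1/2}\|(ku,\nabla u)\|_{L^2(\Omega\cap3B_i)},\qquad b_i:=\|\partial_nu\|_{L^2(\partial\Omega\cap3B_i)},\qquad\varphi_i:=R^{1/2}\|f\|_{L^2(\Omega\cap3B_i)},$$
$$\varpi_i:=R^{-1/2}\|p-c_i\|_{L^2(\Omega\cap3B_i)}+\|p-c_i\|_{L^2(\partial\Omega\cap3B_i)}.$$
We write $a,b,\varphi,\varpi$ for the $\ell^q$ norms of these finite sequences.

Replacing $3B_i$ by $B_i$ changes $a$ and $b$ only by bounded factors. Moreover, $\varpi_i$ is bounded by a multiple of the same expression with any other constant in place of $c_i$, because $|\Omega\cap3B_i|\gtrsim R^d$ and $|\partial\Omega\cap3B_i|\lesssim R^{d-1}$. All constants below are independent of $R$.

**Lemma 2.3 (Pressure estimate).** *For $2\le q\le\infty$, we have $\varpi\lesssim b$.*

*Proof.* Let $g:=\partial_nu$. Multiplying (2.4) by a gradient and using Green's identity gives
$$\int_\Omega\nabla p\cdot\nabla v=\int_{\partial\Omega}g\cdot\nabla v\qquad\text{for all }v\in C^\infty(\overline\Omega).\tag{2.5}$$
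For any smooth tangential field $g$, (2.5) determines a harmonic $p$ up to a constant. We prove the lemma for all such $g$, normalising $p$ by $\int_{\partial\Omega}p=0$. Taking $v$ harmonic with $\partial_nv=p$ and using (2.1), we obtain
$$\|p\|_{L^2(\partial\Omega)}\lesssim\|g\|_{L^2(\partial\Omega)}.\tag{2.6}$$

*The case $q=2$.* If $\ell(x_i)\le4R$, replace $c_i$ by zero and note that $\Omega\cap3B_i\subset\{\ell<7R\}$. Otherwise Poincaré's inequality gives $\varpi_i^2\lesssim\int_{3B_i}\ell|\nabla p|^2$. Summing in $i$ and using (2.2) and (2.6) proves the claim.

*The case $q=\infty$.* Fix $i$ and let $t_l:=2^{l+2}R$. By a smooth partition of unity, write $g=\sum_{l\ge0}g_l$, with $g_0$ supported in $16B_i$ and $g_l$ supported in $\{t_l\le|x-x_i|\le4t_l\}$ for $l\ge1$. Then $\|g_l\|_{L^2}\lesssim2^{l(d-1)/2}b$.

Let $p_l$ be the corresponding normalised solutions of (2.5). By the case $q=2$, $p_0$ contributes $O(b)$ to $\varpi_i$. If $l\ge1$ and $g_l\neq0$, then $\ell<5t_l$ on $\Omega\cap B(x_i,t_l)$. Hence (2.2), (2.3) and (2.6) give
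$$\operatorname{osc}_{\Omega\cap3B_i}p_l\lesssim2^{-l\beta}\,t_l^{(1-d)/2}\|g_l\|_{L^2}\lesssim2^{-l\beta}R^{(1-d)/2}b .$$
Thus $p_l$ contributes $O(2^{-l\beta}b)$ to $\varpi_i$, and these contributions are summable.

*The general case.* Partition $\partial\Omega$ into sets $E_i\subset B_i$. Then $b$ is comparable to the $\ell^q$ norm of $(\|g\|_{L^2(E_i)})_i$. The map $g\mapsto(p-c_i)_i$ is linear and extends to tangential $L^2$ fields, so the Riesz–Thorin theorem applies. ∎

**Lemma 2.4 (Rellich estimate).** *For $2\le q\le\infty$, we have $b+\varpi\lesssim a+(a\varphi)^{1/2}$.*

*Proof.* Define
$$T_{jl}[u,p]:=\partial_ju\cdot\partial_lu-\tfrac12\big(|\nabla u|^2-k^2|u|^2\big)\delta_{jl}-p\,\partial_ju_l .\tag{2.7}$$
By (2.4), $\partial_lT_{jl}=-f\cdot\partial_ju$ in $\Omega$, and $Tn=\frac12|\partial_nu|^2n$ on $\partial\Omega$.

Choose a vector field $Y$, bounded in $C^1$, with $Y\cdot n\ge1$ on $\partial\Omega$. The divergence theorem applied to $\chi_iY_jT_{jl}[u,p-c_i]$ gives
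$$\|\partial_nu\|^2_{L^2(\partial\Omega\cap B_i)}\lesssim a_i(a_i+\varpi_i+\varphi_i).$$
Taking $\ell^{q/2}$ norms and using Lemma 2.3, we get $b^2\lesssim a(a+b+\varphi)$. The result follows. ∎

### 2.3 An inequality for positive tensors

Fix a real, even $\psi\in C_c^\infty(\{|\xi|<1/4\})$ with $\psi=1$ for $|\xi|\le1/8$.

**Lemma 2.5.** *Consider scalars $\rho\ge0$, $m\ge0$ and $\nu$, vectors $J$ and $\mu$, a symmetric matrix $\Sigma\ge0$, and an antisymmetric matrix $W$. Suppose that all are real Schwartz functions on $\mathbb R^d$ with Fourier support in the unit ball. Let $\theta:=\frac14\Delta\rho-\frac12\operatorname{div}J$, and assume that*
$$\operatorname{div}\Sigma=\nabla\theta+\operatorname{div}W+\mu,\qquad\operatorname{tr}\Sigma=\rho+2\theta+\nu,\tag{2.8}$$
$$|J|^2\le m\rho,\qquad|W|^2\le m\operatorname{tr}\Sigma,\qquad\|m\|_{L^1}+\|\mu\|_{L^1}+\|\nu\|_{L^1}\lesssim1.\tag{2.9}$$
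*Then $\|\rho\|_{L^s}+\|\operatorname{tr}\Sigma\|_{L^s}\lesssim1$ for $q_d/2\le s\le\infty$.*

*Proof.* For the bounded vector fields $Y$ used below, (2.8) implies
$$\int\Sigma_{jl}\partial_lY_j=\int\big(\theta\operatorname{div}Y+W_{jl}\partial_lY_j-\mu\cdot Y\big).\tag{2.10}$$

**Step 1: linear growth of the mass.** Let $\tau:=\rho+\operatorname{tr}\Sigma$ and
$$M:=\sup_{x\in\mathbb R^d,\ r\ge1}\frac1r\int_{B(x,r)}\tau<\infty .$$
Fix $x$ and $r\ge1$, and let $\lambda(y):=(r^2+|y-x|^2)^{1/2}$. A dyadic decomposition gives $\int\tau\lambda^{-j}\lesssim Mr^{1-j}$ for $j=2,3$. By (2.9) and the Cauchy–Schwarz inequality,
$$\int(|J|+|W|)\lambda^{-1}\lesssim M^{1/2}.\tag{2.11}$$
Integration by parts then shows that
$$\Big|\int\theta w\Big|\lesssim Mr^{-2}+M^{1/2}\qquad\text{if }|\nabla^jw|\lesssim\lambda^{-1-j}\text{ for }j\le2.\tag{2.12}$$

Take $Y=\nabla\lambda$ in (2.10). The $W$ term vanishes by antisymmetry, and $\nabla^2\lambda\ge r^2\lambda^{-3}I$. Therefore
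$$\int r^2\lambda^{-3}\operatorname{tr}\Sigma\lesssim1+M^{1/2}+Mr^{-2}.$$
By the second equation in (2.8) and by (2.12), the same bound holds with $\rho$ in place of $\operatorname{tr}\Sigma$. It thus holds for $r^{-1}\int_{B(x,r)}\tau$.

Given $r_*\ge1$, we apply this for $r\ge r_*$ and enlarge smaller balls to radius $r_*$. This yields
$$M\lesssim r_*(1+M^{1/2})+M/r_* .$$
Fixing $r_*$ large gives $M\lesssim1$.

The condition on the Fourier supports now implies that $\tau$ and $m$ are uniformly bounded. Hence so are $J$, $W$ and $\theta$. It follows that, for all $x$ and all $r>0$,
$$\int_{B(x,r)}\tau\lesssim r,\qquad\int\frac{|W(x+y)|}{|y|}\,dy\lesssim1.\tag{2.13}$$

**Step 2: a bounded vector field.** Let $\kappa(y):=y/|y|^2$. We claim that
$$\Xi_j:=\kappa_j*\operatorname{tr}\Sigma-\kappa_l*\Sigma_{jl}\qquad\text{satisfies}\qquad\|\Xi\|_{L^\infty}\lesssim1.\tag{2.14}$$
If $Y$ is homogeneous of degree zero and smooth away from the origin, then
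$$\sup_x\Big|\int\Sigma(x+y):\nabla Y(y)\,dy\Big|\lesssim1 .$$
Indeed, in (2.10) the $W$ term is bounded by (2.13). For the $\theta$ term, split $\operatorname{div}Y$ into an integrable part supported in the unit ball and a part covered by (2.12) with $r=1$.

Let $\Sigma^\perp:=\operatorname{tr}\Sigma-|y|^{-2}\Sigma y\cdot y\ge0$, where $\Sigma=\Sigma(x+y)$. The choice $Y=y/|y|$ gives $\int|y|^{-1}\Sigma^\perp dy\lesssim1$. The choice $Y=y_jy/|y|^2$ then gives (2.14), since
$$\frac{y_j\operatorname{tr}\Sigma-(\Sigma y)_j}{|y|^2}=\frac{2y_j}{|y|^2}\,\Sigma^\perp-\Sigma:\nabla\Big(\frac{y_jy}{|y|^2}\Big).$$

**Step 3: a positive quadratic expression.** With $\omega:=\xi/|\xi|$, set
$$\Gamma:=\omega\operatorname{tr}\widehat\Sigma-\widehat\Sigma\omega,\qquad Q:=\operatorname{Re}\int|\xi|^{2-d}\,\widehat\Sigma\omega\cdot\overline\Gamma\,d\xi .$$
We claim that $Q\ge0$. We have $2\operatorname{Re}(\widehat\Sigma\omega\cdot\overline\Gamma)=\mathcal B_\omega(\widehat\Sigma,\overline{\widehat\Sigma})$, where
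$$\mathcal B_\omega(S,S'):=(S\omega\cdot\omega)\operatorname{tr}S'+(S'\omega\cdot\omega)\operatorname{tr}S-2S\omega\cdot S'\omega .$$
For real vectors $v$ and $v'$,
$$\mathcal B_\omega(v\otimes v,v'\otimes v')=|(v\cdot\omega)v'-(v'\cdot\omega)v|^2 .$$

If $d=2$, this equals $\det(v,v')^2$, which does not depend on $\omega$. If $d=3$, it equals $|v\times v'|^2-(\omega\cdot v\times v')^2$. Its product with $|\xi|^{-1}$ is then the Fourier transform of $\pi^{-2}(y\cdot v\times v')^2/|y|^4$, because $y_jy_l/|y|^4$ has transform $\pi^2(\delta_{jl}-\omega_j\omega_l)/|\xi|$.

In both cases $|\xi|^{2-d}\mathcal B_\omega$ is the transform of a kernel that is non-negative on pairs of positive semidefinite matrices. Parseval's identity gives $Q\ge0$.

**Step 4: a Sobolev bound on $\rho$.** Let $\mathcal H:=L^2(\{|\xi|\le1\},|\xi|^{2-d}d\xi)$ and $N:=\||\xi|\widehat\rho\|_{\mathcal H}$. We show that $N\lesssim1$.

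The functions $\widehat\mu$ and $\widehat\nu$ are bounded, so they are $O_{\mathcal H}(1)$. The same is true of $\widehat J$. For $d=2$, this follows from $|J|^2\le m\rho\lesssim m$. For $d=3$, the inequality $2|J(x)||J(y)|\le m(x)\rho(y)+m(y)\rho(x)$ and Step 1 give
$$\|\widehat J\|^2_{\mathcal H}\lesssim\iint\frac{|J(x)||J(y)|}{|x-y|^2}\le\iint\frac{m(x)\rho(y)}{|x-y|^2}\lesssim1 .$$

By (2.8),
$$\widehat\Sigma\omega=\widehat\theta\,\omega+\widehat W\omega-i\widehat\mu/|\xi| .$$
Inserting this in the first factor of $Q$ splits it as $Q_\theta+Q_W+Q_\mu$.

Since $\widehat\kappa$ is a constant multiple of $|\xi|^{1-d}\omega$, the transform $\widehat\Xi$ is a constant multiple of $|\xi|^{1-d}\Gamma$. Thus $|Q_\mu|\lesssim\|\mu\|_{L^1}\|\Xi\|_{L^\infty}\lesssim1$.

Next, $\widehat W\omega\cdot\omega=0$. By (2.13),
$$Q_W=-\operatorname{Re}\int|\xi|^{2-d}\,\widehat W\omega\cdot\overline{\big(\widehat W\omega-i\widehat\mu/|\xi|\big)}\,d\xi\le C\Big|\int\mu_j\,(\kappa_l*W_{jl})\Big|\le C .$$

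Finally, $\omega\cdot\Gamma=\widehat\rho+\widehat\theta+\widehat\nu+i\omega\cdot\widehat\mu/|\xi|$ by (2.8). Hence
$$\widehat\theta/|\xi|=-\tfrac14|\xi|\widehat\rho+O_{\mathcal H}(1),\qquad|\xi|\,\omega\cdot\Gamma=\big(1-\tfrac14|\xi|^2\big)|\xi|\widehat\rho+O_{\mathcal H}(1).$$
The real part of the $\mathcal H$ inner product of these two functions is $Q_\theta$. Altogether,
$$0\le Q\le-\tfrac3{16}N^2+C(N+1),$$
and so $N\lesssim1$.

**Step 5: conclusion.** We use the standard argument for refined Sobolev inequalities; compare [GMO]. By (2.13), $|\psi(D/\Lambda)\rho|\le C_1\Lambda^{d-1}$ for all $\Lambda>0$. Choosing $\Lambda(t)$ so that $C_1\Lambda(t)^{d-1}=t/2$, we get
$$|\{\rho>t\}|\lesssim t^{-2}\int_{|\xi|\ge\Lambda(t)/8}|\widehat\rho|^2d\xi .$$
Let $s=q_d/2$, so that $(d-1)(s-2)=4-d>0$. Multiplying by $t^{s-1}$ and integrating in $t$ gives
$$\int\rho^s\lesssim\int|\xi|^{4-d}|\widehat\rho|^2=N^2\lesssim1 .$$
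Larger $s$ follow since $\rho\lesssim1$. The bound on $\operatorname{tr}\Sigma$ follows from (2.8), Bernstein's inequalities, and $|J|\le m+\rho$. ∎

### 2.4 The $L^q$ estimate at scale $R$

**Lemma 2.6.** *If (2.4) holds, $k^{-1}\le R\le R_0$, and $q_d\le q\le\infty$, then*
$$\|u\|_{L^q(\Omega)}\lesssim k^{\delta(q)-1}(a+\varphi).$$

*Proof.* By Lemma 2.4, it is enough to show that
$$\|u\|_{L^q(\Omega\cap B_i)}\lesssim k^{\delta(q)-1}(a_i+b_i+\varpi_i+\varphi_i).$$
Replace $(u,p,f)$ by $(u,k^{-1}(p-c_i),k^{-2}f)(\cdot/k)$, and $R$ by $kR$. This multiplies each of the four local quantities by $k^{(d-3)/2}$ and the $L^q$ norm by $k^{d/q}$. Since $\delta(q)-1=\frac{d-3}2-\frac dq$, we may assume that
$$k=1,\qquad R\ge1,\qquad c_i=0,\qquad a_i+b_i+\varpi_i+\varphi_i\le1 .$$
On the dilated domain, the trace theorem and Lemma 2.2 with $r=1$ hold uniformly.

Extend $u,p,f$ by zero. Put $\chi:=\chi_i$, $U:=\chi u$, $P:=\chi p$, and $h:=\operatorname{div}U=u\cdot\nabla\chi$. Let $\sigma:=\partial_nu-pn$ on $\partial\Omega$, and let $ds$ denote surface measure. As distributions on $\mathbb R^d$,
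$$-\Delta U-U+\nabla P=F+\chi\sigma\,ds,\tag{2.15}$$
where $F:=\chi f-2(\nabla\chi\cdot\nabla)u-u\Delta\chi+p\nabla\chi$. Our normalisation gives
$$\|U\|_{H^1}+\|P\|_{L^2}\lesssim R^{1/2},\qquad\|F\|_{L^2}+\|h\|_{H^1}\lesssim R^{-1/2}.\tag{2.16}$$

**Conservation laws.** Let $T:=T[U,P]$, as in (2.7). In $\Omega$ we have $\partial_lT_{jl}=-F\cdot\partial_jU-P\partial_jh$, and on $\partial\Omega$ we have $Tn=\frac12\chi^2|\partial_nu|^2n$. By (2.16),
$$\operatorname{div}T\ \text{ is a measure on }\mathbb R^d\text{ of total variation }O(1).\tag{2.17}$$
Similarly,
$$|\nabla U|^2-|U|^2-\operatorname{div}\big(\tfrac12\nabla|U|^2-PU\big)=F\cdot U+Ph=O_{L^1}(1).\tag{2.18}$$
There is no surface term in (2.18), because the field in parentheses vanishes on $\partial\Omega$.

**Splitting into low and high frequencies.** The divergence of the equation for the zero extension of $u$ is $\Delta p=\operatorname{div}(\sigma\,ds)$. Hence $\Delta P=\operatorname{div}G_1-G_0$, where
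$$G_1:=\chi\sigma\,ds+2p\nabla\chi,\qquad G_0:=\nabla\chi\cdot\sigma\,ds+p\Delta\chi .$$
By the trace theorem, $\|G_1\|_{H^{-1}}\lesssim1$ and $\|G_0\|_{H^{-1}}\lesssim R^{-1}$. Taking the $H^{-1}(\mathbb R^d)$ inner product with $P$ gives
$$\|\nabla P\|_{H^{-1}}^2\lesssim\|\nabla P\|_{H^{-1}}+R^{-1/2}.$$
Together with (2.15), this shows that $\nabla P$ and $(\Delta+1)U$ are $O_{H^{-1}}(1)$.

Set $P_0:=\psi(D)P$, $P_1:=P-P_0$, and $U_0:=\psi(D/3)U$. Since $\widehat{U_0}$ is supported in $|\xi|\le3/4$, we obtain
$$\|\nabla P_0\|_{L^2}+\|P_1\|_{L^2}+\|U_0\|_{H^1}\lesssim1.\tag{2.19}$$

Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on the unit ball and $\widehat\phi$ supported in $|\xi|<1/8$. The products of $\nabla P_0$ with $U-U_0$ and with $\nabla(U-U_0)$ have Fourier support in $|\xi|\ge1/8$, so convolution with $\phi$ annihilates them. By (2.16) and (2.19),
$$\begin{aligned}\phi*\partial_l(P_0\partial_jU_l)&=\phi*(\nabla P_0\cdot\partial_jU_0+P_0\partial_jh)=O_{L^1}(1),\\ \phi*\operatorname{div}(P_0U)&=\phi*(\nabla P_0\cdot U_0+P_0h)=O_{L^1}(1).\end{aligned}\tag{2.20}$$

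**Completing the square.** Let $Z_{jl}:=\partial_jU_l-\frac12P_1\delta_{jl}$, and define
$$\rho:=\phi*|U|^2,\qquad e:=\phi*|\nabla U|^2,\qquad m:=\phi*P_1^2,\qquad J:=\phi*(P_1U),$$
$$\Sigma:=\phi*(ZZ^{\mathsf T}),\qquad W:=\tfrac12\,\phi*\big(P_1(Z-Z^{\mathsf T})\big).$$
These are Schwartz functions, because $U$ and $P$ have compact support and $P_0$ is Schwartz. The pointwise bounds in (2.9) follow from the Cauchy–Schwarz inequality, and $\|m\|_{L^1}\lesssim1$ by (2.19).

By (2.18) and (2.20), $e-\rho=2\theta+O_{L^1}(1)$. Expanding $ZZ^{\mathsf T}$ gives
$$\operatorname{tr}\Sigma=e-\phi*(P_1h)+\tfrac d4m,$$
$$\phi*T_{jl}=\Sigma_{jl}-W_{jl}-\big(\tfrac14m+\tfrac12(e-\rho)\big)\delta_{jl}-\phi*(P_0\partial_jU_l).$$
Take the divergence of the last identity, and use (2.17), (2.20) and Bernstein's inequality in $L^1$. We find that (2.8) holds with $\mu,\nu=O_{L^1}(1)$.

Lemma 2.5 and the inequality $e\lesssim\operatorname{tr}\Sigma+m$ now give $\|\rho+e\|_{L^{q/2}}\lesssim1$. By Lemma 2.2 with $G=u+f$,
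$$|u|^2\lesssim\rho+e+\phi*|\chi f|^2\qquad\text{on }\Omega\cap B_i .$$
The last term is $O(1)$ in $L^1\cap L^\infty$, and the proof is complete. ∎

### 2.5 Proof of Part (a) of Theorem 1.3 and of Theorem 1.4

Let $q\ge q_d$ and $\delta:=\delta(q)$.

**A bound on quasimodes.** We apply Lemma 2.6 with $R=R_0$, using $\|\nabla u\|^2_{L^2}\le k^2\|u\|^2_{L^2}+\|f\|_{L^2}\|u\|_{L^2}$. Every solution of (2.4) then satisfies
$$\|u\|_{L^q}\lesssim(1+k)^\delta\big(\|u\|_{L^2}+(1+k)^{-1}\|f\|_{L^2}\big).\tag{2.21}$$
The case $k<R_0^{-1}$ follows from the case $k=R_0^{-1}$ by adding a bounded multiple of $u$ to $f$.

If $g\in\mathcal V$ and $z\notin[0,\infty)$, then $u:=(A-z)^{-1}g$ and its pressure are smooth on $\overline\Omega$. They solve (2.4) with $f=g+(z-k^2)u$, and $\|u\|_{L^2}\le\eta^{-1}\|g\|_{L^2}$. Hence
$$\|(A-k^2-ik)^{-1}g\|_{L^q}\lesssim k^{\delta-1}\|g\|_{L^2}\qquad(k\ge1).\tag{2.22}$$

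**The resolvent bound.** Now take $k:=|z|^{1/2}$, so that $\eta\le k^2$ and $|z-k^2|\le2\eta$. Let $R:=Kk/\eta\ge k^{-1}$, where $K\ge1$ is a constant to be chosen.

Suppose first that $R\le R_0$. Let $\gamma$ be the $\ell^q$ norm of $\gamma_i:=R^{1/2}\|g\|_{L^2(\Omega\cap3B_i)}$. Then $\varphi\le\gamma+2Ka$, and Lemma 2.4 gives
$$\varpi\lesssim K^{1/2}a+\gamma .\tag{2.23}$$
Multiplying the resolvent equation by $\chi_i\overline u$ and integrating, we get
$$\int\chi_i|\nabla u|^2-z\int\chi_i|u|^2=\int\big(\chi_ig-(\nabla\chi_i\cdot\nabla)u+(p-c_i)\nabla\chi_i\big)\cdot\overline u .$$
The right-hand side is $O\big(k^{-1}a_i(\gamma_i+a_i+\varpi_i)\big)$. For the left-hand side, note that $|s-zt|\ge\eta t$ when $s,t\ge0$. Therefore
$$s+k^2t\le|s-zt|+2k^2t\le3k^2\eta^{-1}|s-zt| .\tag{2.24}$$
Taking $\ell^{q/2}$ norms and using (2.23), we arrive at
$$Ka^2\lesssim a(\gamma+a+\varpi)\lesssim a\gamma+K^{1/2}a^2,$$
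with constants independent of $K$. We fix $K$ large enough to absorb the last term. Then $a+\varphi\lesssim\gamma$, and Lemma 2.6 and Hölder's inequality give
$$\|u\|_{L^q}\lesssim k^{\delta-1}\gamma\lesssim k^{\delta-1}R^{1+\delta}\|g\|_{L^q}\lesssim\eta^{-1}(k^2/\eta)^\delta\|g\|_{L^q}.$$

If instead $R>R_0$, then $\eta\lesssim k$ and $1+k\lesssim k^2/\eta$. Since $\|f\|_{L^2}\le3\|g\|_{L^2}$, the same final bound follows directly from (2.21).

**Passage to the Lipschitz domain.** We return to the original $\Omega$. Let $g\in\mathcal V$ and, for large $j$, let $u_j$ be the solution of the resolvent problem on $\Omega_j$, extended by zero.

The spaces $V(\Omega_j)$ increase and have dense union in $V$. The form of $A-z$ is coercive by (2.24). Céa's lemma therefore gives $u_j\to(A-z)^{-1}g$ in $H^1$. By Fatou's lemma and density, (1.1) and (2.22) hold on $\Omega$.

Since $\|(A-k^2-ik)\Pi_k\|_{X^2\to X^2}\lesssim k$, the bound (2.22) proves Theorem 1.3(a) for $q\ge q_d$. Interpolation with $q=2$ gives the remaining range. ∎

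### 2.6 Proof of Part (b) of Theorem 1.3

By Part (a) and interpolation, it suffices to treat $q=22/5$, for which $\delta:=\delta(q)=7/22$. We write $H_k^s$ and $W_k^{s,q}$ for the Sobolev spaces on $\Omega$ in which each derivative is weighted by $k^{-1}$. Call a family $v$ of smooth functions a *quasimode* if, for every integer $s\ge0$,
$$\|v\|_{H^s_k}+k^{-1}\|(\Delta+k^2)v\|_{H^s_k}\lesssim_s1 .$$

**Scalar quasimodes.** By [GZZ, Theorem 1.1], the Dirichlet Laplacian satisfies
$$\|\mathbf 1_{[j,j+1)}(\sqrt{-\Delta_D})\|_{L^2\to L^q}\lesssim(1+j)^\delta .$$
Since $\sum_{j\ge0}(1+j)^{2\delta}(1+|j-k|)^{-2}\lesssim k^{2\delta}$, the Cauchy–Schwarz inequality gives $\|v\|_{L^q}\lesssim k^\delta$ for every quasimode vanishing on $\partial\Omega$.

By Sobolev embedding, a family that is $O(k^{-1})$ in every $H_k^s$ is $O(k^{\delta-1/2})$ in every $W_k^{s,q}$. Applying this to $k^{-2}(\Delta+k^2)v$ and using $W^{2,q}$ regularity for the Dirichlet problem, we obtain
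$$\|v\|_{W^{2,q}_k}\lesssim k^\delta\qquad\text{for quasimodes with }v|_{\partial\Omega}=0.\tag{2.25}$$

**The change of unknowns.** Let $u=\Pi_ku$ with $\|u\|_{L^2}=1$. Let $f:=(A-k^2)u$, with pressure $p$ as in (2.4), and set
$$H:=k^{-2}\nabla p,\qquad w:=u-H=-k^{-2}(\Delta u+f).$$
The field $H$ is harmonic, and $(\Delta+k^2)w=-f$. Elliptic regularity for $A$ shows that $u$ and $k^{-1}f$ are bounded in each $H_k^s$. Thus $w$ is a quasimode.

In a collar of $\partial\Omega$, use $t=\ell(x)$ as a coordinate and extend $n$ independently of $t$. Up to first-order terms, $\Delta=\partial_t^2+\Delta_t$, where $\Delta_t$ is the Laplacian of the level surface. Let $\chi(t)$ be a cutoff to the collar that equals one near $t=0$.

The Dirichlet-to-Neumann map $\mathcal N$ of the Laplacian is pseudodifferential with principal symbol $|\xi'|$. We can therefore choose a smooth family $\mathcal N_t$ of first-order operators on $\partial\Omega$ such that $\mathcal N_0=\mathcal N$ and $\mathcal N_t^2+\Delta_t$ has order one. The operator $\mathcal R:=n+\nabla_{\partial\Omega}\mathcal N^{-1}$, with $\mathcal N^{-1}$ set to zero on constants, has order zero. It maps the normal derivative of a harmonic function to the boundary value of its gradient. Define
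$$w_0:=\chi\,n\cdot w,\qquad v_0:=k^{-1}\chi\,n\cdot(\partial_t+\mathcal N_t)w,\qquad v_1:=w-\mathcal Rw_0 .$$
These are quasimodes, since commuting any of the operators involved with $\Delta$ raises its order by at most one.

On $\partial\Omega$ we have $w=-H$, which is the gradient of a harmonic function. Hence $v_1=0$ there. Also $(\partial_t+\mathcal N)w=\partial_tu$ is tangential on $\partial\Omega$, so $v_0=0$ there. Thus (2.25) applies to both $v_0$ and $v_1$.

Modulo errors that are $O(k^{-1})$ in every $H^s_k$,
$$k^{-1}(\partial_t-\mathcal N_t)v_0\equiv k^{-2}\Delta w_0\equiv-w_0 .$$
Therefore $\|w_0\|_{W^{1,q}_k}\lesssim k^\delta$. Since $\mathcal R$ is bounded on $L^q(\partial\Omega)$ and on $W^{1,q}(\partial\Omega)$, the identity $w=v_1+\mathcal Rw_0$ gives $\|w\|_{W_k^{1,q}}\lesssim k^\delta$.

**The harmonic part.** The Poisson kernel bounds and the trace inequality give
$$\|H\|_{L^q(\ell<1/k)}\lesssim k^{-1/q}\|w\|_{L^q(\partial\Omega)}\lesssim\|w\|_{W_k^{1,q}}\lesssim k^\delta .$$
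Lemma 2.4 with $R=R_0$ gives $\|\partial_nu\|_{L^2(\partial\Omega)}\lesssim k$. By (2.2) and (2.6), $\|H\|_{L^2(\ell>1/(2k))}\lesssim k^{-1/2}$. The mean-value property then gives $\|H\|_{L^q(\ell>1/k)}\lesssim k^\delta$. As $u=w+H$, the proof is complete. ∎

### 2.7 Proof of the "if" part of Corollary 1.5

For $s\ge0$, decompose $(1-s)_+^\alpha=\sum_{j\ge0}2^{-j\alpha}m_j(s)$. Here $m_j\in C_c^\infty([-2,2])$ is supported in an interval of length $O(2^{-j})$, and $|m_j^{(l)}|\lesssim2^{jl}$. With $\chi\in C_c^\infty(-1,1)$ equal to one near zero, let
$$\widetilde m_j(s+it):=\chi(2^jt)\sum_{l=0}^2m_j^{(l)}(s)\frac{(it)^l}{l!}.$$
Then $|\overline\partial\widetilde m_j|\lesssim2^{3j}t^2$. On the support of $\widetilde m_j$, (1.1) gives
$$\|(k^{-2}A-s-it)^{-1}\|_{X^q\to L^q}\lesssim|t|^{-1-\delta(q)}.$$
Since $\delta(q)\le1$, the Helffer–Sjöstrand formula yields
$$\|m_j(k^{-2}A)\|_{X^q\to L^q}\lesssim2^{2j}\int_0^{2^{-j}}t^{1-\delta(q)}dt\lesssim2^{j\delta(q)} .$$
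Thus the operators $S_k^\alpha:X^q\to L^q$ are uniformly bounded when $\alpha>\delta(q)$.

For $g\in\mathcal V$, we have $S_k^\alpha g\to g$ in $D(A)$, which embeds in $L^\infty$ by (2.22). Density gives convergence for all $g\in X^q$. ∎

## 3 Sharpness of the bounds in Theorems 1.3 and 1.4

In this section $\nabla^\perp\Psi:=(\partial_2\Psi,-\partial_1\Psi,0)$. Third components and third variables are omitted when $d=2$. We translate $\Omega$ so that it contains the origin.

**Lemma 3.1 (General lower bound on $\|\Pi_k\|$).** *For every $\Omega$ and every $q$ with $\delta(q)>0$,*
$$\limsup_{k\to\infty}k^{-\delta(q)}\|\Pi_k\|_{X^2\to L^q}>0 .$$

*Proof.* Fix a non-zero divergence-free $v\in C_c^\infty(\mathbb R^d)$ and let $v_k(x):=v(kx)$. For large $k$,
$$k^{-d/q}\lesssim\|v_k\|_{L^q}\lesssim\Big(\sum_{j\ge0}\frac{\|\Pi_j\|^2_{X^2\to L^q}}{(1+j/k)^4}\Big)^{1/2}\|(1+k^{-2}A)v_k\|_{L^2}.$$
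If the claim failed, the right-hand side would be $o(k^{\delta(q)+1/2-d/2})=o(k^{-d/q})$, a contradiction. ∎

**Lemma 3.2 (Eigenfunctions concentrating at the boundary).** *Let $r:=(x_1^2+x_2^2)^{1/2}$. On $\Omega=\{r+|x_3|<1\}$ there are normalised eigenfunctions, with $k\to\infty$, such that*
$$\|u\|_{L^q}\gtrsim k^{\frac{2(d-1)}3(\frac12-\frac1q)} .$$
*On the unit ball of $\mathbb R^3$ there are normalised eigenfunctions, with $k\to\infty$, such that $\|u\|_{L^q}\gtrsim k^{\frac76(\frac12-\frac1q)}$.*

*Proof.* Let $m$ be a large integer. Consider the fields whose cylindrical components are $e^{im\vartheta}$ times functions of $(r,x_3)$. They form a reducing subspace for $A$. Their Cartesian components contain only the angular frequencies $m$ and $m\pm1$, so on this subspace
$$\int|\nabla u|^2\ge(m-1)^2\int r^{-2}|u|^2 .\tag{3.1}$$

Take $0\neq\zeta\in C_c^\infty(\{(s,t):|t|<s<1\})$, and let
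$$\Psi:=e^{im\vartheta}\zeta\big(m^{2/3}(1-r),m^{2/3}x_3\big),\qquad v:=\nabla^\perp\Psi .$$
Direct differentiation gives $\|v\|_{L^2}\ge m\|\Psi\|_{L^2}$ and $\|(\Delta+m^2)v\|_{L^2}\lesssim m^{7/3}\|\Psi\|_{L^2}$. The lowest eigenvalue in the subspace therefore satisfies
$$(m-1)^2\le k^2\le m^2+Cm^{4/3}.$$
By (3.1), its normalised eigenfunction has $\int(r^{-2}-1)|u|^2\lesssim m^{-2/3}$. Half of its mass thus lies in $\Omega\cap\{1-r\le C'm^{-2/3}\}$, a set of measure $O(m^{-2(d-1)/3})$. Hölder's inequality gives the first claim.

In the ball, let $v$ be the lowest Dirichlet eigenfunction of the Laplacian with angular part $(x_1+ix_2)^m/|x|^m$. This whispering-gallery mode has $k\sim m$ and concentrates in a set of measure $O(m^{-2/3-1/2})$; see [SS, §1].

The field $u:=x\times\nabla v$ is a Stokes eigenfunction with zero pressure. It has $u_3=imv$ and $\|u\|_{L^2}^2=m(m+1)\|v\|_{L^2}^2$. Hölder's inequality applied to $v$ gives the second claim. ∎

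**Lemma 3.3 (Divergence of the Riesz means).** *For every $\Omega$, every $q\ge q_d$, and $0<\alpha\le\delta(q)$, the norms $\|S_k^\alpha\|_{X^q\to L^q}$ are unbounded as $k\to\infty$.*

*Proof.* We transplant to $\mathbb R^d$, as in [KeST]. Suppose that the norms are bounded, and let $A_k$ be the Stokes operator on $k\Omega$.

Regard $(1+A_k)^{-1}$ as a self-adjoint contraction on $L^2(\mathbb R^d)^d$, equal to zero on the orthogonal complement of $X^2(k\Omega)$. By Céa's lemma, it converges strongly to $(1-\Delta)^{-1}$ composed with the Leray projection. Continuous functions of these contractions also converge strongly. By scaling and Fatou's lemma,
$$\|(1+\Delta)_+^\alpha\nabla^\perp\Psi\|_{L^q}\lesssim\|\nabla\Psi\|_{L^q}\qquad\text{for all }\Psi\in C_c^\infty(\mathbb R^d).$$

Let $\mathcal K(|x|)$ be the kernel of $(1+\Delta)_+^\alpha$. Bernstein's inequality gives
$$\Big|\int\frac{x_2}{|x|}\,\mathcal K'(|x|)\,\Psi(x)\,dx\Big|\lesssim\|\nabla\Psi\|_{L^q}.\tag{3.2}$$
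Since $\mathcal K(s)=c\,s^{-d/2-\alpha}J_{d/2+\alpha}(s)$, there are constants $c'\ne0$ and $s_0$ with
$$\mathcal K'(s)=c's^{-(d+1)/2-\alpha}\big(\cos(s-s_0)+O(s^{-1})\big).$$
Take
$$\Psi:=x_2|x|^{-1-d/q}\cos(|x|-s_0)\,\chi_L(|x|),$$
where $\chi_L\ge0$ is supported in $[1,L+1]$, equals one on $[2,L]$, and is uniformly bounded in $C^1$. For large $L$, the left-hand side of (3.2) is
$$\gtrsim\int_2^Ls^{\delta(q)-\alpha-1}ds\gtrsim\log L .$$
The right-hand side is $O((\log L)^{1/q})$, which is a contradiction. ∎

Lemma 3.3 and the uniform boundedness principle give the "only if" part of Corollary 1.5. The lemma also shows that the exponent in (1.1) is optimal on every domain: with a smaller exponent, §2.7 would give uniformly bounded Riesz means for some $0<\alpha<\delta(q)$.
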